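\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\title[Lorentz mirrors on a cylinder: the sharp exponent]
{Sharp exponent for the localization length of the Lorentz mirror model on the 1D cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
For every mirror density $p\in(0,1)$, we show that the Lorentz mirror model on
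the cylinder of circumference $2n$ has localization length $n^{1+o(1)}$.  This
improves Li's bound $O(n^{10})$, and the exponent $1$ is optimal.  In the plane,
we show that a ray penetrates a half-plane to depth $h$ with probability
$h^{-1+o(1)}$, and that its mean square displacement after $t$ steps is at most
$t^{1+o(1)}$.  The proof joins pairs of rays by U-turns assembled from bridges,
with an entropy argument to prescribe the endpoints.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the Lorentz mirror model \cite{RC}, a ray of light travels along the square
lattice and is deflected by randomly placed diagonal mirrors.  On a cylinder of
even circumference every ray is confined.  We determine the exponent of the
length scale on which confinement occurs.

The main new ingredient is a lower bound on the rate at which rays advancing
along the cylinder are joined in pairs.  We use this bound twice.  It first shows
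that the expected number of trajectories crossing a square grows more slowly than
any power of its side.  It then shows that the remaining crossings disappear
within an almost linear distance.

Let
\[
        \cC_n=\Z\times(\Z/2n\Z).
\]
\emph{Lorentz mirror model.}
Fix $p\in(0,1)$.  The vertices of $\Z^2$ or $\cC_n$ receive independent states.
A vertex is vacant with probability $1-p$, and carries each of the two diagonal
mirrors with probability $p/2$.  The three states are the three ways to pair the
four incident edges, and a ray arriving along an edge leaves along its partner.
We write $\Prob$ for the law on either graph.  As in \cite{Li}, let $B_n^{(M)}$ be
the event that no trajectory started in the column $\{0\}\times(\Z/2n\Z)$ leaves
$[-M,M]\times(\Z/2n\Z)$.

\begin{theorem}[Cylinder localization with the sharp exponent]\label{thm:main}
Fix $p\in(0,1)$ and $\eps>0$.  There is $n_*=n_*(p,\eps)$ such that, for all
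integers $n\ge n_*$ and $M\ge1$,
\[
        1-8\exp\left\{-\frac{M}{n^{1+\eps}}\right\}
        \le\Prob\bigl(B_n^{(M)}\bigr)
        \le2\exp\left\{-\frac{n}{100M}\right\}.
\]
In particular, the localization length
$\min\{M:\Prob(B_n^{(M)})\ge1/2\}$ equals $n^{1+o(1)}$.
\end{theorem}

The proof also gives information in the plane.  Let $z_0,z_1,\ldots$ be the ray
on $\Z^2$ with $z_0=(0,0)$ and $z_1=(1,0)$.  Let $\rho(h)$ be the probability that
it reaches column $h$ before returning to column $0$.  Throughout, $\|\cdot\|$ is
the maximum norm.

\begin{theorem}[Planar transport is at most almost diffusive]\label{thm:plane}
Fix $p\in(0,1)$ and $\eps>0$.  There is $C=C(p,\eps)$ such that, for all integers
$h,t\ge1$,
\[
        \frac1{160h}\le\rho(h)\le\frac{C}{h^{1-\eps}},\qquad
        \Prob\Bigl(\max_{i\le t}\|z_i\|\ge h\Bigr)\le\frac{Ct}{h^{2-\eps}},
        \qquad
        \E\max_{i\le t}\|z_i\|^2\le Ct^{1+\eps}.
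\]
\end{theorem}

The closest earlier work is that of Li \cite{Li}, who proved localization on scale
$O(n^{10})$ by switching at winding trajectories, and proposed $2$ as the natural
exponent.  Theorem~\ref{thm:main} shows that the exponent is in fact $1$.  In the
dilute regime $p\le C/n$, Ryan \cite{Ryan} obtained the scale $p^{-2}$.  The
right-hand inequality in Theorem~\ref{thm:main} and the lower bound on $\rho$ are
easy consequences of the parity argument of Kozma and Sidoravicius \cite{KS}; they
are included to show sharpness.  Nahum, Serna, Somoza and Ortu\~no \cite{NSSO}
predict that the mean number of crossings of a square grows logarithmically, which
suggests a localization length of order $n\log n$.  Simulations by Gu and Hao
\cite{GH} show nearly linear growth.

We do not identify the subpolynomial correction.  We also do not improve the bound
of \cite{Li} for the Manhattan model.  In that model only oppositely oriented rays
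can be joined, and the pigeonhole argument of Section~\ref{sec:bootstrap} does not
produce such pairs.

Several of our tools are borrowed.  Bridges and their renewal points come from the
theory of self-avoiding walk \cite{HW,Kesten}.  Counting renewal points to control
the multiplicity of a construction is familiar from \cite{DCH,KP}, and a similar
count for random walk appears in \cite{Peres}.  Gluing a crossing to a reflected
crossing is used in \cite{Li}.  The coupling in Lemma~\ref{lem:smooth} is modelled
on the proof of the entropic Ruzsa triangle inequality; see \cite{Ruzsa}.

The argument runs as follows.  Let $K(d)$ be, roughly, the largest expected number
of crossings of a square of side at most $d$.  At a scale where this maximum is
nearly attained, bridges have total weight about $K$, and each junction between
bridges can be placed in about $K$ ways (Section~\ref{sec:bridges}).  Adding a
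bridge to a path therefore costs almost nothing.  In Section~\ref{sec:uturn} we
use this to join two prescribed points at distance $d$ with probability about
$K(d)/d^2$.  Section~\ref{sec:annihilation} deduces that two advancing rays at
distance $d$ are joined at rate at least about $1/(dK(d))$ per column.  If $K$ grew
polynomially, the crossings of a large square would be so crowded that they could
not survive.  This contradiction is the subject of Section~\ref{sec:bootstrap}.
Both theorems follow in Section~\ref{sec:final}.

\section{Bridges and cuts}\label{sec:bridges}

This section defines the crossing numbers and bounds the number of ways in which a
trajectory can be cut into bridges.  Constants $c,C>0$ may depend on $p$.  Put
$q=\min\{p/2,1-p\}$ and $Q_r=[-r,r]^2$.  The planar law is invariant under all
symmetries of $\Z^2$.

A \emph{path} is a nearest-neighbor sequence $\gamma=(z_0,\ldots,z_k)$ with
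$k\ge1$, and its \emph{interior} is $\{z_1,\ldots,z_{k-1}\}$.  It is \emph{open}
if it is a segment of a trajectory.  This event depends only on the states in the
interior, and we write $w(\gamma)$ for its probability.  The \emph{weight} of a
family of paths is the sum of these probabilities.  An open path is determined by
its first edge and its length, and its reversal $\gamma^{-1}$ is open.  Since the
dynamics is reversible, a ray which enters a finite set eventually leaves it.

Suppose that each of $\gamma_2,\ldots,\gamma_k$ starts where its predecessor ends.
Suppose also that the interiors and the $k-1$ junction vertices are pairwise
disjoint, and that the two edges at each junction are different.  The state needed
at a junction has probability at least $q$, so
\begin{equation}\label{eq:glue}
        w(\gamma_1\cdots\gamma_k)\ge q^{k-1}w(\gamma_1)\cdots w(\gamma_k).
\end{equation}

A \emph{direction} is one of the eight vectors $v\in\Z^2$ with $\|v\|=1$.  A path
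is a \emph{$v$-bridge} of \emph{height} $h\ge1$ if $v\cdot(z_k-z_0)=h$ and
$0<v\cdot(z_i-z_0)<h$ for $0<i<k$.  Bridges in direction $e_1=(1,0)$ are called
\emph{eastward}; they also make sense on cylinders.  Inequality \eqref{eq:glue}
applies to any concatenation of bridges with a common direction.  An open bridge
between two given parallel lines is recovered from any of its edges by following
the trajectory both ways until it meets those lines.  Hence distinct open
$v$-bridges between the same two lines are edge-disjoint.

Let $\rho_v(h)$ be the weight of the $v$-bridges of height $h$ from the origin, so
that $\rho=\rho_{e_1}$ and $\rho_v\le2$.  A \emph{scale} is an element of
$\{1,4,16,\ldots\}$.  For a scale $r$, let $\cB_r(h)$ be the family of eastward
bridges of height $h$ from the origin which stay in $\{|y|\le4r\}$.  Define
\[
        \kappa(r)=r\,w(\cB_r(r)),\qquad
        K(t)=\max\{\kappa(r):r\le t\text{ a scale}\}\quad(t\ge1).
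\]
Then $1\le K(t)\le t$.  Stopping a ray when it first reaches column $h$ gives
\begin{equation}\label{eq:trunc}
        w(\cB_r(h))\ge\kappa(r)/r,\qquad 1\le h\le r.
\end{equation}
Finally, let $Z_r$ count the open eastward bridges of height $r$ in
$[r,2r]\times[-2r,2r]$, together with the open bridges in the three families
obtained from this one by rotation about the origin.  It depends only on states in
the interior of $Q_{2r}$.

\begin{lemma}\label{lem:basic}
Let $r$ be a scale.
\begin{enumerate}
\item[(a)] A family of edge-disjoint open paths from $Q_r$ which reach the
boundary of $Q_{2r}$ has at most $Z_r$ members, and $\E Z_r\le20\kappa(r)$.
\item[(b)] $\rho_v(h)\le160K(h)/h$ for all $v$ and $h$.  The same bound holds on
$\cC_n$ for $v=e_1$ and $h\le n$.
\item[(c)] $\kappa(4r)\le40\kappa(r)$, and $K(4t)\le40K(t)$ for $t\ge1$.
\item[(d)] $\kappa(r)\ge1/40$.  With probability at least $1/8$, the rectangle
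$[0,r]\times[-2r,2r]$ contains an open eastward bridge of height $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stop a path as in (a) at its first boundary vertex, say in column $2r$.  The part
after its last visit to column $r$ is counted by $Z_r$.  Summing over starting
points gives $\E Z_r\le4(4r+1)\kappa(r)/r\le20\kappa(r)$.

If $h\ge4r$, apply (a) to the open $v$-bridges of height $h$ starting at the
$2r+1$ vertices of $Q_r\cap\{v\cdot z=0\}$.  This gives
$\rho_v(h)\le10\kappa(r)/r$, and (c) follows by taking $h=4r$.  For (b), choose $r$
with $4r\le h<16r$; the case $h<4$ is trivial.  When $h\le n$ the box $Q_{2r}$
embeds in $\cC_n$, so the argument applies there too.

For (d) we follow \cite{KS}.  On the cylinder of odd circumference $4r+1$, send a
ray eastward from each vertex of column $0$.  Those which return before reaching
column $2r$ are paired by reversal, so some ray reaches column $2r$.  Two
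translates of $Q_r$ centered on column $0$ cover that column.  Hence
$\Prob(Z_r\ge1)\ge1/2$, and both claims follow from (a) and rotation symmetry.
\end{proof}

Let $\gamma$ start at $z_0$.  An integer $j>v\cdot z_0$ is a \emph{$(v,t)$-cut} of
$\gamma$ if $\gamma$ visits the line $\{v\cdot z=j\}$, and any second visit comes
after a visit to $\{v\cdot z=j+t\}$.  The vertex of the first visit is the
\emph{site} of the cut.  Given a large integer $n$, set
\[
        \Lambda(t)=K(t)\log^4n .
\]

\begin{lemma}[Few cuts]\label{lem:cuts}
Let $n$ be large and let $\cD$ be a set of at most $n^3$ vertices.  Outside an
event of probability $\exp\{-\frac12\log^2n\}$, the following holds for every
direction $v$, every integer $1\le t\le n$ and every open path: each interval of
length $t$ contains at most $\Lambda(t)$ of its $(v,t)$-cuts with sites in $\cD$.
The same is true on $\cC_n$ for $v=e_1$.
\end{lemma}

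\begin{proof}
If $j<j'\le j+t$ are cuts, the part of the path between their sites is a
$v$-bridge.  Put $k=\lceil\log^2n\rceil$.  Suppose that an interval contains more
than $\Lambda(t)$ cuts, and let $z\in\cD$ be the site of the first.  Choosing $k$ of
the others gives at least $((\Lambda(t)-1)/k)^k$ sequences of $k$ consecutive open
$v$-bridges from $z$, each of height at most $t$.  Consecutive bridges have
disjoint interiors.  The expected number of such sequences is therefore at most
\[
        \Bigl(\sum_{h\le t}\rho_v(h)\Bigr)^k\le\bigl(160K(t)(1+\log n)\bigr)^k .
\]
By Markov's inequality, the event has probability at most $e^{-k}$ for given
$z,v,t$.  There are at most $8n^4$ such triples.
\end{proof}

We always apply this lemma to count decompositions of open paths.  In each
application the count is deterministically at most $n^C$, and its expectation is at
least $n^{-C}$.  For large $n$, discarding the exceptional event therefore removes
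at most half of the expectation.  We do so without further comment.

\section{U-turns with prescribed endpoints}\label{sec:uturn}

By \eqref{eq:trunc} we can choose the height of a bridge freely.  About its
transverse displacement we know only that it is bounded and symmetric.  The next
lemma shows that this is enough to prescribe both coordinates of a sum of
displacements.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $s\ge1024$ be a scale and $m\ge1$ an integer.  Let $(H,Y)$ and $(H',Y')$ be
random vectors in $\Z^2$ such that
\begin{itemize}
\item $H$ is uniform on $\{1,\ldots,s\}$, $|Y|\le4s$, and $(H,-Y)$ has the law of
$(H,Y)$;
\item $H'$ is uniform on $\{1,\ldots,s/16\}$ and $|Y'|\le s/4$.
\end{itemize}
Let $\mu$ be the law of $(H+\xi,Y)$, where $\xi$ is independent and uniform on
$\{0,1\}$.  Let $\check\mu(z)=\mu(-z)$, and let $\nu$ be the law of $(Y',H')$.
There are $1\le k\le m$ and $z_*\in\Z^2$ with $\|z_*\|\le3s$ such that
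\[
        \bigl(\mu^{*(2k+4)}*\check\mu^{*2k}*\nu^{*2}\bigr)(z)
        \ge c_m\,s^{-2-1280/m}
        \qquad\text{whenever }\|z-z_*\|\le s/64,
\]
where $c_m>0$ depends only on $m$.
\end{lemma}

\begin{proof}
Write $\Ent$ for Shannon entropy.  A convolution of at most $m+2$ of the three
measures is supported on at most $(Cms)^2$ points, so its entropy is at most
$\ell=2\log(Cms)$.  Hence some $1\le k\le m$ satisfies
\[
        \Ent(\mu^{*(k+1)})-\Ent(\mu^{*k})\le\ell/m .
\]
Put $\pi=\check\mu^{*k}*\mu*\nu$ and $\phi=\mu^{*(k+1)}*\pi$.  We must bound
$\phi*\phi$ from below.

Take $(H,Y)$, $(H',Y')$, two fair bits $\xi,\xi'$ and $S\sim\mu^{*k}$ to be
independent, and set
\[
\begin{gathered}
        V=(H+\xi,Y),\qquad V'=(H+\xi',-Y),\qquad V''=(Y',H'),\\
        W=V+V'+V''=(2H+\xi+\xi'+Y',\,H').
\end{gathered}
\]
Although $V$ and $V'$ are dependent, each has law $\mu$.  Thus
$S+V'\sim\mu^{*(k+1)}$ and $V+V''-S\sim\pi$.  The definition of convolution gives
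\[
        \phi(W)\ge
        \E\left[\frac{\mu^{*(k+1)}(S+V')\,\pi(V+V''-S)}{\mu^{*k}(S)}
        \,\middle|\,V,V',V''\right].
\]
By Jensen's inequality,
\begin{equation}\label{eq:jensen}
        \E\log\phi(W)\ge\Ent(\mu^{*k})-\Ent(\mu^{*(k+1)})-\Ent(\pi)
        \ge-\ell-\ell/m .
\end{equation}

The variable $2H+\xi+\xi'$ has point masses at most $1/(2s)$, with equality on
$\{3,\ldots,2s+1\}$.  So $\Prob(W=z)\le8/s^2$ for all $z$, with equality on the
square $\Sigma=(s,0)+\{1,\ldots,s/16\}^2$, and $\Prob(W\in\Sigma)=1/32$.  Let
$F=\log(s^2\phi)$.  Then $\E F^+(W)\le\E[s^2\phi(W)]\le8$, and \eqref{eq:jensen}
yields
\[
        \E F^-(W)\le\frac2m\log s+C_m .
\]
By Markov's inequality, $\phi\ge c_ms^{-2-640/m}$ on at least nine tenths of
$\Sigma$.  Call these points good.

Let $z_*=(2s+s/16+1,\,s/16+1)$ be the center of $\Sigma+\Sigma$.  If
$\|z-z_*\|\le s/64$, then $|\Sigma\cap(z-\Sigma)|\ge\frac9{16}|\Sigma|$.  Hence
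there are at least $|\Sigma|/3$ points $u$ such that $u$ and $z-u$ are both good.
Summing $\phi(u)\phi(z-u)$ over them proves the lemma.
\end{proof}

We now fix the setting for the rest of this section and the next.  Let
$\sigma\in(0,1)$, and put
\[
        m=\lceil1280/\sigma\rceil,\qquad \eta=\frac{\sigma}{4m+6}.
\]
Let $n^\sigma\le L\le n$, and let $1\le d_0\le n$ be an integer.  A scale $r$ is
\emph{regular} if $\kappa(r)\ge n^{-\eta}K(r)$.  We assume that
\begin{equation}\label{eq:R}\tag{R}
        [t/L,t]\text{ contains a regular scale whenever }
        \max\{1,d_0/L^2\}\le t\le Ln .
\end{equation}
Constants $c,C$ may now depend on $\sigma$ as well, and $n$ is sufficiently large
in terms of $p$ and $\sigma$.  In particular, factors of the form $C\log^Cn$ are at
most $L^{1/2}$.  The letter $A$ denotes \emph{absolute} constants, which may change
from line to line.  Their independence of $\sigma$ is essential in
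Section~\ref{sec:bootstrap}.

\begin{lemma}[Thin bridges]\label{lem:thin}
Assume \eqref{eq:R}, and let $d$ be an integer with
$\max\{3200,d_0/2\}\le d\le n$.  Let $\tau$ be the probability that there is an
open eastward bridge of height $d$ from the origin inside $\{|y|\le d/100\}$.  Then
$\tau\ge L^{-A}K(d)/d$.
\end{lemma}

\begin{proof}
Take a scale $r$ with $d/3200<r\le d/800$.  By \eqref{eq:R} there is a regular
scale $r'\in[r,Lr]$.  Lemma~\ref{lem:basic}(c) gives
$\kappa(r)\ge L^{-3}\kappa(r')\ge L^{-4}K(r)$ and $K(r)\ge cK(d)$.

Concatenate $k=6400$ translated bridges from $\bigcup_{r/2<h\le r}\cB_r(h)$.  When
the current endpoint is in row $y$, allow only bridges whose vertical displacement
$Y$ satisfies $yY\le0$.  By symmetry and \eqref{eq:trunc}, the allowed bridges have
weight at least $\kappa(r)/4$.  All junctions lie in $\{|y|\le4r\}$.  The
concatenation therefore stays in $\{|y|\le8r\}\subset\{|y|\le d/100\}$, and its
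height exceeds $d$.

By \eqref{eq:glue}, the expected number of sequences with an open concatenation is
at least $(q\kappa(r)/4)^k$.  An open concatenation is determined by its height,
which is at most $kr$.  Each junction is an $(e_1,r)$-cut, so by
Lemma~\ref{lem:cuts} it has at most $\Lambda(r)$ positions given the preceding one.
Therefore
\[
        \tau\ge\frac{(q\kappa(r)/4)^k}{2kr\Lambda(r)^{k-1}}
        \ge L^{-A}\frac{K(d)}d .\qedhere
\]
\end{proof}

For integers $d\ge1$ and $0\le h\le d/10$, consider the U-shaped region
\[
 \Omega(h,d)=\bigl((0,d]\times[-\tfrac d{10},\tfrac d{10}]\bigr)
 \cup\bigl((\tfrac d3,d]\times[-\tfrac d{10},\tfrac{11d}{10}]\bigr)
 \cup\bigl((h,d]\times[\tfrac{9d}{10},\tfrac{11d}{10}]\bigr).
\]
Let $\cU(h,d)$ be the family of paths from $(0,0)$ to $(h,d)$ whose interior is a
nonempty subset of $\Omega(h,d)$.  Followed from either end, such a path starts
eastward, and it advances by more than $d/5$ columns before it can return to the
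column of that end.  At most one member of $\cU(h,d)$ is open.

\begin{prop}[U-turn estimate]\label{prop:uturn}
Assume \eqref{eq:R}.  For all integers $d_0/2\le d\le n$ and $0\le h\le d/10$,
\[
        w(\cU(h,d))\ge L^{-A}\frac{K(d)}{d^2}.
\]
\end{prop}

\begin{proof}
If $d<1024\cdot10^5m$, the path along three sides of a rectangle has weight at
least $q^{3d}\ge c$, which suffices.  Otherwise let $s$ be the largest regular scale
not exceeding $d/(10^5m)$.  By \eqref{eq:R} we have $s\ge d/L^2$.  Also $s\ge1024$,
because Lemma~\ref{lem:basic}(d) makes $1024$ regular for large $n$.  Put
$u=s/1024$.  We build the U-turn from two large corners, and correct its endpoint
with small steps of size $s$.

\emph{Small steps.}
Choose $H$ uniformly in $\{1,\ldots,s\}$, and then a member of $\cB_s(H)$ with
probability proportional to its weight.  Let $(H,Y)$ be its endpoint.  Define
$(H',Y')$ in the same way at scale $s/16$, and take $\mu,\nu,k,z_*$ from
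Lemma~\ref{lem:smooth}.

An \emph{east step} is a bridge in $\cB_s(h')$ with $h'\le s+1$.  A \emph{west
step} is an east step rotated by $180^\circ$.  A \emph{north step} is a bridge in
$\cB_{s/16}(h')$, $h'\le s/16$, reflected in the line $x=y$.  Extending a bridge by
one straight edge costs a factor at least $q$.  Thus, by \eqref{eq:trunc} and
Lemma~\ref{lem:basic}(c), the east, west and north steps with displacement $z$ have
weight at least $c\kappa(s)\mu(z)$, $c\kappa(s)\check\mu(z)$ and
$c\kappa(s)\nu(z)$, respectively.

\emph{Corners.}
Let $j\in[0.4d,0.6d]$ be an integer.  For each of the $u$ integers
$j'\in[j,j+u)$, stop the thin bridge of Lemma~\ref{lem:thin} at its first visit to
the line $x+y=j'$.  The resulting paths have total weight at least $u\tau$.  The rows
of their endpoints are covered by at most $d/u$ intervals of length $u$.  Keeping the
heaviest interval gives a family $\cH_j$ with
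\[
        w(\cH_j)\ge u^2\tau/d\ge L^{-A}K(d).
\]
Let $\cH'_j$ consist of the reversals of the images of these paths under
$(x,y)\mapsto(-y,-x)$.  We call the members of both families \emph{half-corners}.

The interior of a path in $\cH_j$ lies strictly east of its start, and $x+y$ is
smaller there than at its end.  The interior of a path in $\cH_j'$ lies strictly
south of its end, and $x+y$ is larger there than at its start.  The former path stays
within $d/100$ of its initial row, and the latter within $d/100$ of its final column.
A \emph{$j$-corner} is a member of $\cH_j$ followed by a translated member of
$\cH'_j$.  Its displacement is $(x+y',\,y+x')$, where $(x,y)$ and $(x',y')$ are
endpoints of members of $\cH_j$.  This is within $2u$ of $(j,j)$.

\emph{Assembly.}
Choose integers $j_1,j_2$ such that $(j_1-j_2,\,j_1+j_2)$ is within distance $1$ of
$(h,d)-z_*$.  Both lie in $[0.44d,0.56d]$.  Starting from the origin, concatenate
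\begin{enumerate}
\item $2k+4$ east steps;
\item a $j_1$-corner;
\item two north steps;
\item a $j_2$-corner rotated counterclockwise by $90^\circ$;
\item $2k$ west steps.
\end{enumerate}
Keep only the sequences which end at $(h,d)$.  Whatever the corners are, this
prescribes a total displacement $z$ for the small steps with
$\|z-z_*\|\le4u+1\le s/64$.  Lemma~\ref{lem:smooth} applies to every such $z$.

Each of the $4k+6$ small steps stays within $4s$ of its start, and
$4s(4k+6)\le d/2500$.  Hence the east, north and west steps lie within $d/1000$ of
$(0,0)$, $(j_1,j_1)$ and $(h,d)$, respectively.  The four half-corners lie within
$d/25$ of the four successive segments of the polygonal line
\[
        (0,0),\quad(j_1,0),\quad(j_1,j_1),\quad(j_1,d),\quad(h,d).
\]
Two pieces which are not kept apart by these bounds are separated by a vertical,
horizontal or diagonal line through a junction.  Thus \eqref{eq:glue} applies.  Apart
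from the two endpoints of the whole path, the east steps and the first half-corner
lie in $\{x>0\}$, while the last half-corner and the west steps lie in $\{x>h\}$.
So the concatenation belongs to $\cU(h,d)$.  The expected number of sequences with an
open concatenation is therefore at least
\begin{equation}\label{eq:tuples}
        c\,\kappa(s)^{4k+6}\bigl(L^{-A}K(d)\bigr)^4s^{-2-1280/m}.
\end{equation}

\emph{Multiplicity.}
There are $4k+9$ junctions.  Each has a direction $v$, and along the path these
directions are $(1,0)$, $(1,1)$, $(0,1)$, $(-1,1)$, $(-1,0)$ in this order.  The piece
preceding a junction ends at its first visit to a line $\{v\cdot z=i\}$.  Given the
start of that piece, $i$ lies in a known interval of length $2s$.  After the junction,
the path stays strictly beyond this line until it has advanced by $d/3\ge2s$ or has
ended.  So $i$ is a $(v,2s)$-cut of the part of the path following the previous
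junction.  By Lemma~\ref{lem:cuts}, the open member of $\cU(h,d)$ arises from at most
$\Lambda(2s)^{4k+9}$ sequences.

Divide \eqref{eq:tuples} by this number.  We have $K(2s)=K(s)\le K(d)$ and $s\le d$.
Regularity of $s$ and the choice of $m$ and $\eta$ give
$(\kappa(s)/K(s))^{4k+6}\ge L^{-1}$ and $s^{-1280/m}\ge L^{-1}$.  The proposition
follows.
\end{proof}

\section{Cone arms and the annihilation estimate}\label{sec:annihilation}

We now work on $\cC_n$.  In this section $z=(z_1,z_2)$ denotes the coordinates of a
vertex, and $|z_2-z_2'|$ is the distance in $\Z/2n\Z$.  An \emph{arm} is an eastward
bridge which starts in column $0$.  Let $X_t$ be the number of open arms of height
$t$, and put $f(t)=\E X_t$.  Distinct open arms of equal height have distinct
endpoints.  We have $X_1=2n$, and every $X_t$ is even, since returning rays are paired
by reversal.  For $t<t'$, the difference $X_t-X_{t'}$ counts the eastward rays from
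column $0$ which reach column $t$ but not column $t'$ before returning.

To attach a U-turn to two arms of different heights, we need the longer arm to keep
away from the tip of the shorter one.  Call an arm with endpoint $b$ a \emph{cone arm}
if all its vertices $z$ satisfy
\[
        |z_2-b_2|\le d_0/100+L^3(b_1-z_1).
\]
Fix an integer $T\ge1$, put $N=\lfloor n/10\rfloor$, and let $\cY$ be the set of open
cone arms with height in $(T,T+2N]$.  We use Lemma~\ref{lem:cuts} with $\cD$ equal to
the union of the columns in $(T,T+2n]$.

\begin{lemma}\label{lem:cone}
Assume \eqref{eq:R} and $f(T+N)\ge1/2$.  Then $\E|\cY|\ge L^{-1}nf(T+N)$.
\end{lemma}

\begin{proof}
Choose a regular scale $r_1\in[n/(40L),n/40]$.  As long as $r_i>\max\{L,d_0/L\}$,
choose a regular scale $r_{i+1}\in[r_i/L^2,r_i/L]$.  This stops at some $r_k$ with
$k\le1+1/\sigma$.  To an arm with height in $(T,T+N]$, append $k$ translated bridges,
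the $i$th taken from $\bigcup_{r_i/2<h\le r_i}\cB_{r_i}(h)$.  Each of them embeds in
the cylinder, and their total height is at most $2r_1\le N$.

The result is a cone arm.  Indeed, let $b$ be its endpoint and $z\ne b$ one of its
vertices.  If $z$ is on the original arm, then $L^3(b_1-z_1)\ge L^3r_1/2\ge n$.  If $z$
is on the $i$th bridge, then $|z_2-b_2|\le16r_i$.  For $i<k$ we use
$b_1-z_1\ge r_{i+1}/2\ge r_i/(2L^2)$.  For $i=k$ we use $b_1-z_1\ge1$ and
$16r_k\le d_0/100+L^3$.

The expected number of sequences with an open concatenation is at least
$Nf(T+N)\prod_i(q\kappa(r_i)/2)$.  Given the concatenation, recover the junctions from
last to first.  The start of the $i$th bridge is a cut within $r_i$ columns of its end,
so it has at most $\Lambda(r_i)$ positions.  Hence
\[
        \E|\cY|\ge cnf(T+N)\bigl(n^{-\eta}\log^{-4}n\bigr)^k .
\]
Since $\eta k\le\sigma/2$, the lemma follows.
\end{proof}

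\begin{prop}[Annihilation estimate]\label{prop:kill}
There is an absolute constant $A_1\ge1$ with the following property.  Assume
\eqref{eq:R}, and let $J\ge1$ and $d_0\le d_1\le n$.  Let $\cY'$ be the set of
$\gamma\in\cY$ for which at least $J$ open arms of the same height end at distance in
$[d_0,d_1]$ from the endpoint of $\gamma$.  If $\E|\cY'|\ge1$, then
\[
        f(T)-f(T+2n)\ge L^{-A_1}\,\frac{J\,(\E|\cY'|)^2}{n\,d_1K(d_1)\,f(T)} .
\]
\end{prop}

\begin{proof}
For $d\in\{d_0,2d_0,4d_0,\ldots\}$ with $d\le d_1$, call two open arms
\emph{$d$-neighbors} if they have equal height and their endpoints are at distance in
$[d,2d)$.  Let $\cY_d$ be the set of arms in $\cY$ with at least $J/(2\log n)$
$d$-neighbors.  There are at most $2\log n$ values of $d$, so the sets $\cY_d$ cover
$\cY'$.  Fix $d$ with $\E|\cY_d|\ge\E|\cY'|/(2\log n)$.

Let $\beta,\gamma$ be arms with endpoints $a,b$, and put $d'=|a_2-b_2|$.  Call the
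pair $(\beta,\gamma)$ \emph{joinable} if
\[
        T<a_1\le b_1\le T+2N,\qquad d/2\le d'\le3d,\qquad b_1-a_1\le d'/10,
\]
and every vertex $z$ of $\gamma$ with $z_1\ge a_1$ satisfies $|z_2-b_2|\le d'/10$.

\emph{There are many open joinable pairs.}
Split $(T,T+2N]$ into at most $21nL^3/d$ blocks, each of at most
$\lceil d/(100L^3)\rceil$ consecutive columns.  Group the arms in $\cY_d$ by their first
edge and the block containing their height.  There are at most $21nL^3X_T/d$ nonempty
groups.  By Cauchy--Schwarz, there are at least $d|\cY_d|^2/(42nL^3X_T)$ pairs
$(\gamma',\gamma)$ in a common group such that $\gamma'$ is an initial segment of
$\gamma$, equality being allowed.

Given such a pair, let $\beta$ be a $d$-neighbor of $\gamma'$.  Then
$b_1-a_1\le d/(100L^3)$.  Since $\gamma$ is a cone arm, all its vertices with
$z_1\ge a_1$ satisfy $|z_2-b_2|\le d/50$.  These vertices include the endpoint of
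$\gamma'$, so $0.98d\le d'\le2.02d$.  Thus $(\beta,\gamma)$ is joinable, and it
determines $\gamma'$.  A second use of Cauchy--Schwarz gives
$\E[|\cY_d|^2/X_T]\ge(\E|\cY_d|)^2/f(T)$, with $0/0=0$.  The expected number of open
joinable pairs is therefore at least
\begin{equation}\label{eq:pairs}
        L^{-4}\,\frac{Jd\,(\E|\cY'|)^2}{nf(T)} .
\end{equation}

\emph{Joining a pair.}
Fix a joinable pair of arms.  Place $\Omega(b_1-a_1,d')$ on the cylinder, reflecting
vertically if necessary, so that its U-turns run from $a$ to $b$.  It embeds because
$d'\le n$.  It lies east of column $a_1$, and in the columns up to $b_1$ it only
contains rows within $d'/10$ of $a_2$.  It is therefore disjoint from $\beta$ and
$\gamma$.  Moreover, neither $a$ nor $b$ is an interior vertex of $\beta$ or $\gamma$.
For every such U-turn $U$, independence gives
\[
        w(\beta U\gamma^{-1})\ge
        q^2\,w(U)\,\Prob(\beta\text{ and }\gamma\text{ are open}).
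\]
By Proposition~\ref{prop:uturn} and Lemma~\ref{lem:basic}(c), the expected number of
triples $(\beta,U,\gamma)$ with $\beta U\gamma^{-1}$ open is at least
$L^{-A}K(d)d^{-2}$ times \eqref{eq:pairs}.

\emph{Multiplicity.}
An open path $\Gamma=\beta U\gamma^{-1}$ is an eastward ray from column $0$, run until
its first return.  Its rightmost column $t$ satisfies $T<t<T+2n$, so there are at most
$X_T-X_{T+2n}$ such paths.  Given $\Gamma$, the triple is determined by $a_1$ and $b_1$,
both of which lie in $[t-3d,t]$.  By the shape of $\Omega$, they are
$(e_1,\lceil d/10\rceil)$-cuts of $\Gamma$ and $\Gamma^{-1}$, respectively.  By
Lemma~\ref{lem:cuts}, $\Gamma$ arises from at most $(30\Lambda(d))^2$ triples.  Hence
\[
        f(T)-f(T+2n)\ge L^{-A}\,\frac{J\,(\E|\cY'|)^2}{n\,dK(d)\,f(T)},
\]
and $dK(d)\le d_1K(d_1)$.
\end{proof}

\section{Scale bootstrap and the number of crossings}\label{sec:bootstrap}

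We show that $K$ grows more slowly than any power.  The first step is to rule out tight
clusters of endpoints.

\begin{lemma}\label{lem:crowd}
Let $n$ be large, let $r\le n/\log^3n$ be a scale, and let $z$ be a vertex of $\cC_n$ in
a column $t\ge n/10$.  With probability at least $1-\exp\{-\log^2n\}$, at most
$\Lambda(r)$ open arms of height $t$ end within distance $r$ of $z$.
\end{lemma}

\begin{proof}
Let $k=\lceil\log^2n\rceil$.  For $1\le i\le k$, cover the boundary of $z+Q_{4ir}$ by
$16i$ translates of $Q_r$ centered on that boundary.  Let $S_i$ be the sum of the
corresponding translates of $Z_r$.  The arms in question are edge-disjoint.  Followed
backwards, each visits one of these boxes and later leaves the concentric translate of
$Q_{2r}$.  By Lemma~\ref{lem:basic}(a), their number is at most $\min_iS_i$.

The variable $S_i$ depends only on states at distance strictly between $(4i-2)r$ and
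$(4i+2)r$ from $z$, so the $S_i$ are independent.  Since
$\E S_i\le320k\kappa(r)\le\Lambda(r)/e$, Markov's inequality gives
$\Prob(\min_iS_i>\Lambda(r))\le e^{-k}$.
\end{proof}

\begin{prop}[Subpolynomial crossing number]\label{prop:K}
As $t\to\infty$, $K(t)=t^{o(1)}$.
\end{prop}

\begin{proof}
Put $g(j)=\log_4K(4^j)$.  Then $g(0)=0$, and the increments of $g$ lie in $[0,3]$ by
Lemma~\ref{lem:basic}(c).  Suppose, for a contradiction, that $g(j)\ge3\alpha j$ for some
$\alpha\in(0,1)$ and infinitely many $j$.  Fix integers
\[
        D_1\ge\frac{2(A_1+4)}\alpha,\qquad D_2\ge\frac{2(D_1+2)}\alpha,\qquad
        D=2D_2+20,\qquad G=\lceil3D/\alpha\rceil+1 .
\]

\emph{A range of steady growth.}
There are arbitrarily large multiples $j_*$ of $D^G$ with $g(j_*)\ge2\alpha j_*$.  The
\emph{slope} of an interval is the increment of $g$ over it divided by its length.  Split
$[0,j_*]$ into $D$ equal parts.  If some part has slope less than $\alpha$, then the slope
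of another part exceeds that of the whole by at least $\alpha/D$.  In that case pass to
the latter part and repeat.  Slopes never exceed $3$, so this stops after at most $G$
splittings.  We obtain an interval $[j_0,j_0+D\ell]\subset[0,j_*]$, with $j_0,\ell$
integers and $\ell\ge j_*/D^G$, all of whose $D$ parts have slope at least $\alpha$.  Since
$g$ increases on each part, each part contains an integer $j$ with $\kappa(4^j)=K(4^j)$.

Choose such a $j$ in $[j_0+(D-4)\ell,\,j_0+(D-3)\ell]$, and set
\[
        R=4^j,\qquad n=5R,\qquad L=4^{2\ell},\qquad
        d_1=R/L^{D_1},\qquad d_0=R/L^{D_2}.
\]
Then $n^\sigma\le L\le n$ with $\sigma=D^{-G}$, which does not depend on $j_*$, and
$n\to\infty$ as $j_*\to\infty$.  On the logarithmic scale, every interval in \eqref{eq:R}
has length $2\ell$ and lies in $[j_0,j_0+D\ell]$.  It therefore contains a whole part, and
\eqref{eq:R} holds.  For $1\le i\le D_2$, the interval $[j-2i\ell,j]$ contains at least
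$i$ parts, so $K(R/L^i)\le L^{-\alpha i/2}K(R)$.  In particular,
\begin{equation}\label{eq:growth}
        K(d_1)\le L^{-A_1-4}K(R),\qquad K(d_0)\le L^{-D_1-2}K(R).
\end{equation}

\emph{Most cone arms have many neighbors.}
Take $T=N=R/2$.  The bridges in $\cB_R(R)$ embed in $\cC_n$, and $\kappa(R)=K(R)$.
Together with Lemma~\ref{lem:basic}(b), this gives
\[
        10K(R)\le f(T+N)\le f(T)\le3200K(R).
\]
By Lemma~\ref{lem:cone}, $\E|\cY|\ge10nK(R)/L$.  Let
\[
        J=\left\lfloor\frac{K(R)d_1}{Ln}\right\rfloor
         =\left\lfloor\frac{K(R)}{5L^{D_1+1}}\right\rfloor .
\]
For large $j_*$, \eqref{eq:growth} gives $J\ge\Lambda(d_0)\ge1$.

Partition each column in $(T,T+2N]$ into at most $3n/d_1$ arcs of at most $d_1$ vertices.
Call an arc \emph{sparse} if at most $2J$ open arms end in it.  The number of open arms
ending in sparse arcs is at most
\[
        2N\cdot\frac{3n}{d_1}\cdot2J\le\frac{2nK(R)}L .
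\]
Outside an event of probability $n^2\exp\{-\log^2n\}$, the conclusion of
Lemma~\ref{lem:crowd} holds with $r=d_0$ at every vertex of these columns.  An open arm
ending in a non-sparse arc then has at least $2J-\Lambda(d_0)\ge J$ endpoints in its column
at distance in $[d_0,d_1]$.  As $|\cY|\le n^2$, we conclude that $\E|\cY'|\ge nK(R)/L$.

\emph{The contradiction.}
Apply Proposition~\ref{prop:kill}, bound its left side by $f(T)$, and use
$J\ge K(R)d_1/(2Ln)$ and \eqref{eq:growth}.  This gives
\[
        \bigl(3200K(R)\bigr)^2\ge f(T)^2
        \ge\frac{K(R)^3}{2L^{A_1+3}K(d_1)}\ge\frac L2\,K(R)^2 .
\]
This is false for large $j_*$, since $L\to\infty$.
\end{proof}

\section{Cylinder localization and planar consequences}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps<1$.  Take $\sigma=\eps/(A_1+4)$, $L=n^\sigma$, $d_0=1$, $d_1=n$ and
$J=1$.  For large $n$, Proposition~\ref{prop:K} and Lemma~\ref{lem:basic}(d) show that every
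scale up to $n^2$ is regular and that $K(n)\le L$.  In particular \eqref{eq:R} holds.  Since
each $X_t$ is even, every open arm is accompanied by another of the same height.  Thus
$\cY'=\cY$.

Suppose that $f(T+2n)\ge1/2$, and let $\theta=f(T+2n)/f(T)$.  Lemma~\ref{lem:cone} and
Proposition~\ref{prop:kill} give $1-\theta\ge L^{-A_1-3}\theta^2$, and hence
\[
        \theta\le1-\tfrac14L^{-A_1-3}.
\]
Starting from $f(1)=2n$, we reach a value at most $1/2$ within
$\lceil4L^{A_1+3}\log(4n)\rceil$ steps of length $2n$.  So there is an integer
$T_*\le nL^{A_1+4}=n^{1+\eps}$ with $f(T_*)\le1/2$.  By parity,
$\Prob(X_{T_*}>0)\le1/4$.

A trajectory from column $0$ which passes column $M$ contains an eastward bridge from column
$iT_*$ to column $(i+1)T_*$ for each $0\le i<\lfloor M/T_*\rfloor$.  The events that such
open bridges exist are independent, and the same reasoning applies to the left.  Therefore
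\[
        1-\Prob\bigl(B_n^{(M)}\bigr)\le2\cdot4^{-\lfloor M/T_*\rfloor}
        \le8\exp\{-M/n^{1+\eps}\}.
\]

For the other inequality, choose a scale $r$ with $M<r\le4M$.  Between columns $0$ and $r$
there is room for $\lfloor2n/(4r+1)\rfloor$ disjoint copies of the rectangle in
Lemma~\ref{lem:basic}(d).  On $B_n^{(M)}$ none of them is crossed.  Thus
\[
        \Prob\bigl(B_n^{(M)}\bigr)\le(7/8)^{\lfloor2n/(17M)\rfloor}
        \le2\exp\{-n/(100M)\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The upper bound on $\rho(h)$ follows from Lemma~\ref{lem:basic}(b) and
Proposition~\ref{prop:K}.  For the lower bound, use \eqref{eq:trunc} and
Lemma~\ref{lem:basic}(d) with a scale $r\in[h,4h)$.

For the second estimate we may assume $h\ge3$.  Choose a scale $r$ with $3r\le h<12r$, and
send a ray eastward from every vertex of $Q_r$.  A ray which moves distance $h$ within $t$
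steps traverses, during those steps, one of the bridges counted by $Z_r$.  By reversibility,
a given directed edge occurs among the first $t$ edges of at most $t$ of the rays.  So at most
$tZ_r$ rays move this far.  Taking expectations,
\[
        \Prob\Bigl(\max_{i\le t}\|z_i\|\ge h\Bigr)
        \le\frac{20t\kappa(r)}{(2r+1)^2}\le\frac{CtK(h)}{h^2}.
\]
Now apply Proposition~\ref{prop:K}.  Multiplying the resulting bound by $2h$ and summing over
$h\le t$ gives the third estimate.
\end{proof}

\end{document}
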